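\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hmargin=2.5cm,vmargin=2.3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\spn}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

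\begin{document}

\title{A counterexample to Berger's conjecture on differentials of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berger conjectured in 1963 that a reduced curve with torsion-free module of K\"ahler differentials is smooth. We construct counterexamples over every field of characteristic different from two. Over an infinite field, such as $\mathbb{Q}$ or $\mathbb{C}$, the curve can be chosen integral and rational, with a single singular point, at which it has many branches.

The same construction disproves the Artinian Berger conjecture of Corti\~nas, Geller and Weibel. The conductor of our curves contains the fourth power of the maximal ideal, while in characteristic zero the conjecture is known to hold when the conductor contains the third power.
\end{abstract}

\maketitle

\section*{Introduction}

Our aim is to show that the first Hochschild homology group of a singular curve can embed into that of its normalisation. Let $R$ be the coordinate ring of a reduced affine curve over a perfect field $k$, and let $S$ be its normalisation. The group $\HH_1(R)$ is the module $\Omega_R$ of K\"ahler differentials, and the kernel of the \emph{comparison morphism}
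\[ \Omega_R=\HH_1(R)\longrightarrow \HH_1(S)=\Omega_S \]
is the torsion submodule of $\Omega_R$. \emph{Berger's conjecture} \cite{B1,B2} asserts that this kernel is nonzero whenever $R$ is singular. It is also stated for reduced complete local algebras of dimension one, with the universally finite module of differentials in place of $\Omega_R$.

Many cases of the conjecture have been proved, some of them in characteristic zero only. They include complete intersections \cite{B1}, quasi-homogeneous singularities \cite{Sch}, smoothable singularities \cite{Ba,BG}, curves of embedding dimension at most three \cite{He}, curves in the linkage class of a complete intersection \cite{HW}, and curves of small deviation or small multiplicity \cite{U,Gu}. More recent results, for curves with one branch, are in \cite{HMM,MM}. Corti\~nas, Geller and Weibel \cite{CGW} proposed the \emph{Artinian Berger conjecture}. In characteristic zero, it says that if $A$ is a subalgebra of a finite dimensional commutative principal ideal algebra $B$, and $\Omega_A\to\Omega_B$ is injective, then $A$ is a principal ideal algebra. They showed that, in characteristic zero, this implies Berger's conjecture, and that the latter holds when the conductor contains the cube of the maximal ideal. We know of no earlier counterexample to either conjecture.

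Our construction has a parallel in the Hochschild cohomology of finite dimensional algebras. For a trivial extension $C\ltimes E$, Assem, Gatica, Schiffler and Taillefer compare $\HH^1(C\ltimes E)$ with $\HH^1(C)$. They show that the bimodule maps $f\colon E\to C$ satisfying $xf(y)+f(x)y=0$ extend to derivations, and account for a direct summand of the kernel of their projection morphism, see \cite[Theorem 4.4 and Lemma 5.4]{AGST}. Such alternating maps also occur in \cite{CMRS}. We use maps of this kind to perturb the generators of a graded curve. The identity $xf(y)+f(x)y=0$, imposed modulo cubic terms, leaves the associated graded ring unchanged. At the same time, the expression $xf(y)-f(x)y$ gives a nonzero value on the normalisation to the form $x\,dy-y\,dx$, which was torsion before the perturbation.

To state this precisely, assume that $k$ has characteristic different from two. Let $F$ be a finite product of copies of $k$, and let $V$ be a subspace of $F$ containing $1$. Write $V^j$ for the span of the products of $j$ elements of $V$, and assume that $V^4=F$. The \emph{cone} of $V$ is the graded subalgebra $C=\bigoplus_{j\geq0}V^jt^j$ of $F[t]$.

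\begin{thmIntro}\label{thmA}
Let $f\colon V\to F$ be a linear map such that $xf(y)+f(x)y\in V^3$ for all $x,y\in V$. Assume that
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item the map $\Omega_C\to\Omega_{F[t]}$ is injective in all degrees $j\geq3$;
\item the map $\Lambda^2V\to F/V^3$ induced by $x\wedge y\mapsto xf(y)$ is injective.
\end{enumerate}
Then
\[ R=k\oplus\{xt+f(x)t^2\mid x\in V\}\oplus V^2t^2\oplus V^3t^3\oplus t^4F[t] \]
is a subalgebra of $F[t]$, and $\Omega_R$ is torsion-free.
\end{thmIntro}

The two conditions pull in opposite directions. The first asks for many quadratic relations among the elements of $V$, and the second asks that $V^3$ still be far from all of $F$. We meet both by taking for $F$ an algebra built from the subspaces of $\FF_2^n$. This gives our main result.

\begin{thmIntro}\label{thmB}
Let $k$ be a field of characteristic different from two, and let $n\geq14$ be even.
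\begin{enumerate}[(a)]
\item There is a reduced affine curve $\operatorname{Spec}R$ over $k$ such that $\Omega_R$ is torsion-free, with exactly one singular point $\mm$. The embedding dimension at $\mm$ is $2^n$, and the conductor contains $\mm^4$. If $k$ is infinite, then $R$ can be chosen to be a domain with normalisation $k[u]$.
\item The completion of $R$ at $\mm$ is a reduced, non-regular complete local algebra of dimension one whose universally finite module of differentials is torsion-free.
\item The algebra $A=R/\mm^4$ is not a principal ideal algebra. It is a subalgebra of a finite product $B$ of copies of $k[t]/(t^4)$, and $\Omega_A\to\Omega_B$ is injective.
\end{enumerate}
\end{thmIntro}

Thus Berger's conjecture and the Artinian Berger conjecture are both false, and the exponent three in the theorem of \cite{CGW} cannot be increased. Our singularities have many branches and are not Gorenstein. We do not decide the conjecture for unibranch curves, for Gorenstein curves, or in characteristic two.

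Section~\ref{sec:prelim} collects the standard results that we use. In Section~\ref{sec:comparison}, we describe the comparison morphism of a cone in low degrees and introduce the alternating maps. Theorem~\ref{thmA} is proved in Section~\ref{sec:perturbed}. Section~\ref{sec:subspaces} reduces its hypotheses to a packing problem for subspaces of $\FF_2^n$. We solve this problem and deduce Theorem~\ref{thmB} in Section~\ref{sec:counter}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Differentials}

From now on, $k$ is a field of characteristic different from two, and algebras are commutative $k$-algebras with identity. For an algebra $R$, we write $d\colon R\to\Omega_R$ for the universal $k$-linear derivation. The formation of $\Omega_R$ commutes with localisation, and for an ideal $I$ we have
\begin{equation}\label{eq:quotient}
\Omega_{R/I}=\Omega_R/(I\Omega_R+dI).
\end{equation}
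If $R$ is graded, then so is $\Omega_R$, in such a way that $d$ preserves degrees. If $R$ is finitely generated, then $\Omega_R$ is a finitely generated $R$-module. If moreover $\widehat R$ is the completion of $R$ at a maximal ideal with residue field $k$, then the universally finite module of differentials of $\widehat R$ is $\Omega_R\otimes_R\widehat R$. These facts can be found in \cite{K}.

A module is \emph{torsion-free} if every non-zero-divisor of the ring acts injectively on it.

\subsection{Finite fields and matchings}

Let $q$ be a power of two. The \emph{subspace polynomial} of an $\FF_2$-subspace $W$ of $\FF_q$ is $P_W(X)=\prod_{w\in W}(X-w)$. It is a linear combination of the monomials $X^{2^i}$, see \cite[Theorem 3.52]{LN}. It therefore defines an $\FF_2$-linear endomorphism of $\FF_q$ with kernel $W$.

We need Weil's bound for Kloosterman sums. Here $\Tr\colon\FF_q\to\FF_2$ is the trace.

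\begin{thm}[{\cite[Theorem 5.45]{LN}}]\label{thm:weil}
If $\alpha,\beta\in\FF_q$ are not both zero, then
\[ \Big|\sum_{u\in\FF_q^\times}(-1)^{\Tr(\alpha u+\beta u^{-1})}\Big|\leq2\sqrt q. \]
\end{thm}

We also use the following standard consequence of Hall's marriage theorem.

\begin{thm}[\cite{Ha}]\label{thm:hall}
Let $m\geq1$. Suppose that, in a finite bipartite graph, each vertex of the first part has at least $m$ neighbours and each vertex of the second part has at most $m$ neighbours. Then some matching covers the first part.
\end{thm}

\section{The comparison morphism of a cone}\label{sec:comparison}

In this section and the next, $F$ is a finite product of copies of $k$, and $V$ is a subspace of $F$ with $1\in V$ and $V^4=F$. We set $V^0=k$. The cone $C=\bigoplus_{j\geq0}V^jt^j$ is generated in degree one, and $V^j=F$ for all $j\geq4$. For $j\geq1$, let
\[ \varphi_j\colon(\Omega_C)_j\longrightarrow(\Omega_{F[t]})_j=Ft^{j-1}dt \]
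be the component of degree $j$ of the comparison morphism. Condition (C1) says that $\varphi_j$ is injective for $j\geq3$.

The quotient of $C$ by its elements of degree at least two is the trivial extension $k\ltimes V$, in which the product of any two elements of $V$ is zero. By \eqref{eq:quotient}, applied to the symmetric algebra of $V$, we have
\[ \Omega_{k\ltimes V}\cong V\oplus\Lambda^2V, \]
where $dx$ corresponds to $x$ and $x\,dy$ to $x\wedge y$. The second summand accounts for the kernel of $\varphi_2$. The forms in part (b) below are the familiar torsion forms of a graded curve, compare \cite{Sch,CGW}.

\begin{lem}\label{lem:cone}
\begin{enumerate}[(a)]
\item The image of $\varphi_j$ is $V^jt^{j-1}dt$, and $\varphi_1$ is injective.
\item The linear map $\eta\colon\Lambda^2V\to(\Omega_C)_2$ given by $\eta(x\wedge y)=xt\,d(yt)-yt\,d(xt)$ is an isomorphism onto $\Ker\varphi_2$.
\end{enumerate}
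\end{lem}

\begin{proof}
(a) The space $(\Omega_C)_j$ is spanned by the forms $(x_1t)\cdots(x_{j-1}t)\,d(x_jt)$ with $x_i\in V$, and such a form is sent to $x_1\cdots x_jt^{j-1}dt$. For $j=1$, every element is of the form $d(xt)$, with image $x\,dt$.

(b) Clearly $\varphi_2\eta=0$. Since $2\,xt\,d(yt)=d(xyt^2)+\eta(x\wedge y)$, every element of $(\Omega_C)_2$ can be written $d(ct^2)+\eta(\xi)$ with $c\in V^2$ and $\xi\in\Lambda^2V$. Its image is $2ct\,dt$, which vanishes only if $c=0$. Hence the image of $\eta$ is $\Ker\varphi_2$. Finally, the projection $\Omega_C\to\Omega_{k\ltimes V}$ sends $\eta(\xi)$ to $2\xi$, so $\eta$ is injective.
\end{proof}

The next definition resembles that of the space $\cale(E)$ of \cite[Section 4]{AGST}, whose notation we borrow, and the lemma is modelled on \cite[Lemma 5.4]{AGST}.

\begin{defn}
We denote by $\cale(V)$ the space of linear maps $f\colon V\to F$ such that $xf(y)+f(x)y\in V^3$ for all $x,y\in V$.
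\end{defn}

Let $M=F\oplus F/V^3$. It is a $(k\ltimes V)$-module, with $x\in V$ acting by $x\cdot(a,b)=(0,xa+V^3)$.

\begin{lem}\label{lem:derivation}
A linear map $f\colon V\to F$ belongs to $\cale(V)$ if and only if the map $k\ltimes V\to M$ given by $(\lambda,x)\mapsto(f(x),0)$ is a derivation. In this case, the corresponding morphism $\Omega_{k\ltimes V}\to M$ restricts to a linear map
\[ \beta_f\colon\Lambda^2V\to F/V^3,\qquad\beta_f(x\wedge y)=xf(y)+V^3. \]
\end{lem}

\begin{proof}
The Leibniz rule need only be checked on pairs $x,y\in V$. Their product in $k\ltimes V$ is zero, so the rule says that $xf(y)+yf(x)$ vanishes in $F/V^3$. The corresponding morphism sends $x\,dy$ to $x\cdot(f(y),0)=(0,xf(y)+V^3)$.
\end{proof}

Condition (C2) says that $\beta_f$ is injective.

\begin{example}
Let $V=F=k^N$ with $N\geq2$. Then $C=k[X_1,\ldots,X_N]/(X_aX_b\mid a\neq b)$ is the ring of the coordinate axes. For $a\neq b$ we have $X_a^2\,dX_b=-X_aX_b\,dX_a=0$. So for $j\geq3$ the space $(\Omega_C)_j$ is spanned by the forms $X_a^{j-1}dX_a$, and (C1) holds. On the other hand $F/V^3=0$, so no map $f$ satisfies (C2).
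\end{example}

\section{Perturbed cones}\label{sec:perturbed}

In order to obtain integral curves as well, we allow a more general normalisation than $F[t]$. Let $S$ be a finitely generated smooth algebra of pure dimension one, and let $t\in S$ be a non-zero-divisor with $S/tS=F$. The idempotents of $F$ lift uniquely to each $S/t^jS$. We thus get compatible algebra morphisms $F[t]/(t^j)\to S/t^jS$. They are isomorphisms, because they induce isomorphisms of the associated graded rings. We treat them as identifications. Applying \eqref{eq:quotient} to $t^{j+1}S$, we also obtain
\[ \Omega_S/t^j\Omega_S=\big(F[t]/(t^j)\big)\,dt, \]
and $d$ is given by differentiation with respect to $t$.

Fix $f\in\cale(V)$. Inside $B=S/t^4S=F[t]/(t^4)$, consider the subspace
\[ A=k\oplus\{xt+f(x)t^2\mid x\in V\}\oplus V^2t^2\oplus V^3t^3. \]
For $x,y\in V$ and $c\in V^2$, we have in $B$
\[ (xt+f(x)t^2)(yt+f(y)t^2)=xyt^2+\big(xf(y)+f(x)y\big)t^3,\qquad(xt+f(x)t^2)\,ct^2=xct^3. \]
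Since $f\in\cale(V)$, it follows that $A$ is a local subalgebra of $B$. We let $R$ be the inverse image of $A$ in $S$, and we set $\mm=R\cap tS$.

\begin{lem}\label{lem:R}
\begin{enumerate}[(a)]
\item The algebra $R$ is finitely generated and reduced of dimension one, with normalisation $S$. We have $R/\mm=k$, and $R_\pp=S_\pp$ for every prime ideal $\pp\neq\mm$ of $R$.
\item We have $\mm^j=R\cap t^jS$ for all $j$, and $\bigoplus_j\mm^j/\mm^{j+1}=C$ as a subalgebra of $\bigoplus_jt^jS/t^{j+1}S=F[t]$. In particular, $\mm^4=t^4S$ and $\dim_k\mm/\mm^2=\dim_kV$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The subalgebra $R$ has finite codimension in $S$. So $S$ is a finite $R$-module, and $R$ is finitely generated by the Artin--Tate lemma. Since $t^4S\subseteq R$, the rings $R$ and $S$ have the same total ring of fractions, and they agree at every prime of $R$ not containing $t^4S$. The only prime containing $t^4S$ is $\mm$, because $A$ is local and finite dimensional.

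(b) Put $N_j=R\cap t^jS$. By the definition of $A$, the image of $N_j$ in $t^jS/t^{j+1}S$ is $V^jt^j$ for $j\leq3$. For $j\geq4$, it is $Ft^j=V^jt^j$. Thus $\bigoplus_jN_j/N_{j+1}=C$. As $C$ is generated in degree one, $N_j=\mm^j+N_{j+1}$ for all $j$, and so $N_j=\mm^j+N_{4j}$. But $N_{4j}=(t^4S)^j\subseteq\mm^j$, hence $N_j=\mm^j$.
\end{proof}

Let $\psi\colon\Omega_R\to\Omega_S$ be the comparison morphism. For $j\geq1$, it induces a map
\[ \psi_j\colon\mm^{j-1}\Omega_R/\mm^j\Omega_R\longrightarrow t^{j-1}\Omega_S/t^j\Omega_S=Ft^{j-1}dt. \]

\begin{lem}\label{lem:graded}
There are surjections $\pi_j\colon(\Omega_C)_j\to\mm^{j-1}\Omega_R/\mm^j\Omega_R$ with $\psi_j\pi_j=\varphi_j$. Hence $\psi_j$ has image $V^jt^{j-1}dt$ and kernel $\pi_j(\Ker\varphi_j)$.
\end{lem}

\begin{proof}
We have $d(\mm^j)\subseteq\mm^{j-1}\Omega_R$. Therefore $d$ induces a derivation from $C=\bigoplus_j\mm^j/\mm^{j+1}$ to the graded $C$-module $G=\bigoplus_{j\geq1}\mm^{j-1}\Omega_R/\mm^j\Omega_R$. Let $\pi\colon\Omega_C\to G$ be the corresponding morphism. The module $G$ is generated by $\Omega_R/\mm\Omega_R$, which is spanned by the classes of the elements of $d\mm$. So $\pi$ is surjective. The maps $(\bigoplus_j\psi_j)\pi$ and $\bigoplus_j\varphi_j$ are $C$-linear and both send $d(xt)$ to $x\,dt$, so they are equal.
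\end{proof}

Under (C1), the only $\psi_j$ which can have a kernel is $\psi_2$. We now show that, under (C2), the elements of this kernel are detected one step further along the filtration.

\begin{prop}\label{prop:strict}
Assume \textup{(C1)} and \textup{(C2)}. Then $\psi^{-1}(t^j\Omega_S)=\mm^j\Omega_R$ for all $j\geq3$.
\end{prop}

\begin{proof}
One inclusion is clear. For the other, choose a linear map $V\to\mm$, written $x\mapsto\tilde x$, such that $\tilde x\equiv xt+f(x)t^2$ modulo $t^4S$. Define $\theta\colon\Lambda^2V\to\mm\Omega_R$ by
\[ \theta(x\wedge y)=\tilde x\,d\tilde y-\tilde y\,d\tilde x. \]
The class of $\theta(\xi)$ modulo $\mm^2\Omega_R$ is $\pi_2\eta(\xi)$. Modulo $t^3\Omega_S$, we have
\[ \psi(\tilde x\,d\tilde y)\equiv(xt+f(x)t^2)(y+2f(y)t)\,dt\equiv xyt\,dt+\big(2xf(y)+f(x)y\big)t^2dt. \]
Exchanging $x$ and $y$ and subtracting, we get
\begin{equation}\label{eq:theta}
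\psi\theta(x\wedge y)\equiv\big(xf(y)-f(x)y\big)t^2dt\pmod{t^3\Omega_S}.
\end{equation}
The class of $xf(y)-f(x)y$ in $F/V^3$ is $2\beta_f(x\wedge y)$.

Now let $j\geq3$, and let $\omega\in\Omega_R$ satisfy $\psi(\omega)\in t^j\Omega_S$. We use Lemmas~\ref{lem:cone} and~\ref{lem:graded}. Since $\psi_1$ is injective, $\omega\in\mm\Omega_R$. The class of $\omega$ then lies in $\Ker\psi_2$, so that
\[ \omega=\theta(\xi)+\omega'\qquad\text{with }\xi\in\Lambda^2V\text{ and }\omega'\in\mm^2\Omega_R. \]
By the description of the image of $\psi_3$, we have $\psi(\omega')\equiv ct^2dt$ modulo $t^3\Omega_S$ for some $c\in V^3$. The coefficient of $t^2dt$ in $\psi(\omega)$ is zero. Reducing it modulo $V^3$ and using \eqref{eq:theta}, we find $2\beta_f(\xi)=0$. By (C2), $\xi=0$, and thus $\omega\in\mm^2\Omega_R$.

By (C1), the maps $\psi_3,\ldots,\psi_j$ are injective. Applying them in turn gives $\omega\in\mm^j\Omega_R$.
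\end{proof}

For $S=F[t]$, part (a) of the following theorem is Theorem~\ref{thmA}.

\begin{thm}\label{thm:criterion}
Assume \textup{(C1)} and \textup{(C2)}.
\begin{enumerate}[(a)]
\item The map $\psi\colon\Omega_R\to\Omega_S$ is injective, and $\Omega_R$ is torsion-free.
\item The completion $\widehat R$ of $R$ at $\mm$ is reduced, and its universally finite module of differentials is torsion-free.
\item The map $\Omega_A\to\Omega_B$ is injective.
\end{enumerate}
\end{thm}

\begin{proof}
(a) By Proposition~\ref{prop:strict}, $\Ker\psi$ is contained in $\bigcap_j\mm^j\Omega_R$. Its localisation at $\mm$ is therefore zero, by Krull's intersection theorem. Its localisations at the other primes are zero by Lemma~\ref{lem:R}(a). Hence $\psi$ is injective. A non-zero-divisor of $R$ is a non-zero-divisor of $S$, because $t^4S\subseteq R$. It acts injectively on the projective $S$-module $\Omega_S$, and so also on $\Omega_R$.

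(b) We have $S\otimes_R\widehat R=F[[t]]$. Since $\widehat R$ is flat over $R$, it is a subring of $F[[t]]$ containing $t^4F[[t]]$, and $\Omega_R\otimes_R\widehat R$ embeds in $\Omega_S\otimes_R\widehat R=F[[t]]\,dt$. We conclude as in (a).

(c) Since $4$ is invertible in $k$, we have $\Omega_B=\Omega_S/t^3\Omega_S$. The map $\Omega_R\to\Omega_A$ is surjective, so by Proposition~\ref{prop:strict} the kernel of $\Omega_A\to\Omega_B$ is the image of $\mm^3\Omega_R$. Now $\psi_4$ is injective, and it maps the classes of the elements of $d(\mm^4)=d(t^4S)$ onto $Ft^3dt$. Hence
\[ \mm^3\Omega_R=d(\mm^4)+\mm^4\Omega_R. \]
As $A=R/\mm^4$, this submodule has zero image in $\Omega_A$ by \eqref{eq:quotient}.
\end{proof}

\section{Algebras of subspaces}\label{sec:subspaces}

We turn to the construction of $F$, $V$ and $f$. Let $E$ be a vector space of finite dimension $n\geq4$ over $\FF_2$. We write $\spn{v_1,\ldots,v_j}$ for the span of vectors $v_1,\ldots,v_j$, and call a subspace of dimension two a \emph{plane}.

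\begin{defn}
A \emph{packing} is a set $\calt$ of four-dimensional subspaces of $E$ such that each three-dimensional subspace of $E$ lies in at most one member of $\calt$.
\end{defn}

Fix a packing $\calt$. Let $\call$ consist of the members of $\calt$ together with all subspaces of $E$ of dimension at most three. Every subspace of a member of $\call$ belongs to $\call$. Let $F=k^{\call}$ be the algebra of functions from $\call$ to $k$. For any subspace $W$ of $E$, define $x_W\in F$ by
\[ x_W(U)=\begin{cases}1&\text{if }W\subseteq U,\\0&\text{otherwise.}\end{cases} \]
For $v\in E$, put $x_v=x_{\spn v}$. Let $V$ be the span of the $x_v$. It contains $x_0=1$. The next lemma is the usual description of a M\"obius algebra, compare \cite{So}.

\begin{lem}\label{lem:mobius}
\begin{enumerate}[(a)]
\item We have $x_Wx_{W'}=x_{W+W'}$, and $x_W=0$ if $W\notin\call$.
\item The $x_W$ with $W\in\call$ and $\dim W\leq j$ form a basis of $V^j$. In particular, $\dim_kV=2^n$ and $V^4=F$, and the classes of the $x_T$ with $T\in\calt$ form a basis of $F/V^3$.
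\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is immediate from the definition. If $\call$ is ordered by dimension, the matrix $(x_W(U))_{W,U\in\call}$ is unitriangular. So the $x_W$ with $W\in\call$ form a basis of $F$, and (b) follows from (a).
\end{proof}

The cone $C$ is generated by the elements $X_v=x_vt$, and
\begin{equation}\label{eq:product}
X_{v_1}\cdots X_{v_j}=x_{\spn{v_1,\ldots,v_j}}t^j.
\end{equation}
Condition (C1) rests on the following computation in $\FF_2^3$, which uses only the quadratic relations of $C$.

\begin{lem}\label{lem:symmetric}
For $u_1,u_2,u_3\in E$, the element $X_{u_1}X_{u_2}\,dX_{u_3}$ of $\Omega_C$ is invariant under permutations of $u_1,u_2,u_3$.
\end{lem}

\begin{proof}
Let $g\colon\FF_2^3\to E$ be the linear map sending the standard basis to $u_1,u_2,u_3$, and put $Y_v=X_{g(v)}$. By \eqref{eq:product}, the product $Y_aY_b$ depends only on $\spn{a,b}$. For a plane $H=\spn{a,b}$ of $\FF_2^3$ and a vector $v\notin H$, we may therefore set
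\[ \omega(v,H)=Y_aY_b\,dY_v. \]
It suffices to show that all these forms are equal.

Let $v,a,b$ be a basis of $\FF_2^3$. Differentiating the relation $Y_vY_a=Y_vY_{a+v}$ and multiplying by $Y_b$, we obtain
\begin{equation}\label{eq:exchange}
\omega(v,\spn{a,b})-\omega(v,\spn{a+v,b})=\omega(a+v,\spn{v,b})-\omega(a,\spn{v,b}).
\end{equation}
The right hand side does not change when $b$ is replaced by $b+v$. Hence
\begin{equation}\label{eq:parallel}
\omega(v,\spn{a,b})-\omega(v,\spn{a+v,b})=\omega(v,\spn{a,b+v})-\omega(v,\spn{a+v,b+v}).
\end{equation}

Fix $v\neq0$, and let $H_0,H_1,H_2,H_3$ be the four planes not containing $v$, in any order. Let $b$ be the nonzero vector of $H_0\cap H_1$, and $a$ that of $H_0\cap H_2$. A nonzero vector other than $v$ lies in exactly two of the $H_i$. So $a\neq b$, and
\[ H_0=\spn{a,b},\quad H_1=\spn{a+v,b},\quad H_2=\spn{a,b+v},\quad H_3=\spn{a+v,b+v}. \]
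Thus \eqref{eq:parallel} reads $\omega(v,H_0)-\omega(v,H_1)=\omega(v,H_2)-\omega(v,H_3)$. The order was arbitrary, so this also holds with $H_2$ and $H_3$ exchanged. Adding the two equations and dividing by $2$, we get $\omega(v,H_0)=\omega(v,H_1)$.

Therefore $\omega(v,H)$ does not depend on $H$, and we denote it by $\omega(v)$. Equation \eqref{eq:exchange} becomes $\omega(a+v)=\omega(a)$ for all linearly independent $a$ and $v$. Any two distinct nonzero vectors are of the form $a$ and $a+v$, so all the forms $\omega(v)$ are equal.
\end{proof}

\begin{prop}\label{prop:C1}
For every packing $\calt$, the cone $C$ satisfies \textup{(C1)}.
\end{prop}

\begin{proof}
Let $j\geq3$. The space $(\Omega_C)_j$ is spanned by the forms
\[ \sigma(v_1,\ldots,v_j)=X_{v_1}\cdots X_{v_{j-1}}\,dX_{v_j}. \]
By Lemma~\ref{lem:symmetric}, $\sigma$ is symmetric in its arguments. By \eqref{eq:product}, and because $j\geq3$, it does not change when $v_1$ is replaced by $v_1+v_2$. These operations generate $\operatorname{GL}_j(\FF_2)$, and two $j$-tuples with the same span lie in the same orbit of this group. So $\sigma(v_1,\ldots,v_j)$ depends only on $W=\spn{v_1,\ldots,v_j}$. We denote it by $\sigma_W$.

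We claim that $\sigma_W=0$ if $W\notin\call$. In this case $j\geq\dim W\geq4$. If $j=4$, then
\[ 4\sigma_W=d(X_{v_1}\cdots X_{v_4})=d(x_Wt^4)=0. \]
Suppose that $j\geq5$. The space $W$ contains a four-dimensional subspace $T\notin\calt$. This is clear if $\dim W=4$. Otherwise, $W$ contains two four-dimensional subspaces meeting in dimension three, and at most one of them is in $\calt$. Choose a $j$-tuple spanning $W$ which begins with a basis of $T$. Then $\sigma_W$ is a multiple of $x_Tt^4=0$. The claim is proved.

Thus $(\Omega_C)_j$ is spanned by the $\sigma_W$ with $W\in\call$ and $\dim W\leq j$. Their images $x_Wt^{j-1}dt$ are linearly independent by Lemma~\ref{lem:mobius}, so $\varphi_j$ is injective.
\end{proof}

It remains to find the map $f$. The packing property provides elements of $F$ whose product with every generator but one lies in $V^3$.

\begin{lem}\label{lem:dual}
Let $T\in\calt$ and $v\in T$. There is an element $\varepsilon(T,v)\in F$ such that, for all $u\in E$,
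\[ x_u\,\varepsilon(T,v)\equiv\begin{cases}x_T&\text{if }u=v\\0&\text{if }u\neq v\end{cases}\pmod{V^3}. \]
\end{lem}

\begin{proof}
For a linear form $\alpha\colon T\to\FF_2$, put $y_\alpha=x_T-2x_{\Ker\alpha}$ if $\alpha\neq0$, and put $y_0=x_T$.

Suppose that $u\notin T$. Then $T+\spn u$ has dimension five. For $\alpha\neq0$, the space $\Ker\alpha+\spn u$ has dimension four and meets $T$ in dimension three. None of these spaces is in $\call$, so $x_uy_\alpha=0$ for all $\alpha$.

Suppose that $u\in T$, so that $x_ux_T=x_T$. Let $\alpha\neq0$. If $\alpha(u)=1$, then $x_ux_{\Ker\alpha}=x_T$. If $\alpha(u)=0$, then $x_ux_{\Ker\alpha}=x_{\Ker\alpha}\in V^3$. Hence $x_uy_\alpha\equiv(-1)^{\alpha(u)}x_T$ modulo $V^3$, and this also holds for $\alpha=0$.

By orthogonality of characters, $\varepsilon(T,v)=\frac1{16}\sum_\alpha(-1)^{\alpha(v)}y_\alpha$ has the required property.
\end{proof}

\begin{prop}\label{prop:C2}
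Assume that every plane of $E$ lies in at least $120$ members of the packing $\calt$. Then there exists $f\in\cale(V)$ satisfying \textup{(C2)}.
\end{prop}

\begin{proof}
Every two-element subset of $E$ lies in a plane, hence in at least $120$ members of $\calt$. Every member of $\calt$ has exactly $\binom{16}2=120$ two-element subsets. By Theorem~\ref{thm:hall}, there is an injective map $\{v,w\}\mapsto T_{vw}=T_{wv}$ from the set of two-element subsets of $E$ to $\calt$ such that $v,w\in T_{vw}$.

Choose a total order on $E$, and define $f$ on the basis $(x_w)_{w\in E}$ of $V$ by
\[ f(x_w)=\sum_{v<w}\varepsilon(T_{vw},v)-\sum_{v>w}\varepsilon(T_{vw},v). \]
By Lemma~\ref{lem:dual}, we have
\[ x_vf(x_w)\equiv\begin{cases}x_{T_{vw}}&\text{if }v<w\\0&\text{if }v=w\\-x_{T_{vw}}&\text{if }v>w\end{cases}\pmod{V^3}. \]
This is alternating in $v$ and $w$, so $f\in\cale(V)$. The map $\beta_f$ sends the basis $(x_v\wedge x_w)_{v<w}$ of $\Lambda^2V$ to distinct members of the basis of $F/V^3$ given in Lemma~\ref{lem:mobius}. It is therefore injective.
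\end{proof}

\section{The counterexamples}\label{sec:counter}

We need a packing which covers every plane many times. Prescribing the leading coefficients of subspace polynomials is a known way of producing subspaces with small intersections, see \cite{BEGR}. We count how often such a family covers a plane.

\begin{lem}\label{lem:packing}
Let $n\geq14$ be even, let $q=2^n$ and let $E=\FF_q$. Let $\calt$ be the set of four-dimensional $\FF_2$-subspaces $T$ of $E$ such that the coefficient of $X^8$ in $P_T(X)$ is zero. Then $\calt$ is a packing, and every plane of $E$ lies in at least $130$ members of $\calt$.
\end{lem}

\begin{proof}
Let $T$ and $T'$ be distinct members of $\calt$. Then $P_T-P_{T'}$ is a nonzero polynomial of degree at most four which vanishes on $T\cap T'$. So $\dim(T\cap T')\leq2$, and $\calt$ is a packing.

For linearly independent $x,y\in E$, we have
\[ P_{\spn{x,y}}(X)=X^4+(x^2+xy+y^2)X^2+xy(x+y)X. \]
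Fix a plane $W$, and write $P_W(X)=X^4+bX^2+cX$. The subspace $I=P_W(E)$ has codimension two in $E$. If $x,y\in I$ are linearly independent, then $T=P_W^{-1}(\spn{x,y})$ is a four-dimensional subspace containing $W$. Each such subspace arises from exactly six ordered pairs $(x,y)$. Moreover $P_T=P_{\spn{x,y}}\circ P_W$, since both sides are monic of degree $16$ and vanish on $T$. Taking the coefficient of $X^8$, we see that $T\in\calt$ if and only if
\begin{equation}\label{eq:conic}
x^2+xy+y^2=b^4.
\end{equation}
Let $s$ be the number of solutions of \eqref{eq:conic} in $I\times I$. The only possible linearly dependent solutions are $(b^2,0)$, $(0,b^2)$ and $(b^2,b^2)$. Hence $W$ lies in at least $(s-3)/6$ members of $\calt$.

Since $n$ is even, $E$ contains an element $\zeta$ with $\zeta^2+\zeta+1=0$. If $b=0$, then each pair $(x,\zeta x)$ with $x\in I\cap\zeta^{-1}I$ is a solution, so $s\geq q/16$.

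Suppose that $b\neq0$. In the linear coordinates $u=x+\zeta y$ and $v=x+\zeta^2y$, equation \eqref{eq:conic} becomes $uv=b^4$, and $I\times I$ becomes a subgroup $J$ of index $16$ in $E\times E$. Therefore
\[ s=\frac1{16}\sum_\chi\sum_{u\neq0}\chi(u,b^4u^{-1}), \]
where $\chi$ runs over the $16$ complex characters of $E\times E$ which are trivial on $J$. The inner sum is $q-1$ for the trivial character. Every other character has the form $\chi(u,v)=(-1)^{\Tr(\alpha u+\beta v)}$ with $(\alpha,\beta)\neq(0,0)$, and its inner sum has absolute value at most $2\sqrt q$ by Theorem~\ref{thm:weil}.

In both cases, $s\geq(q-1-30\sqrt q)/16$. For $q\geq2^{14}$, this gives $s>783$, and so $(s-3)/6>130$.
\end{proof}

We can now prove our main result.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\calt$ be the packing of Lemma~\ref{lem:packing}, and let $\call$, $F$ and $V$ be as in Section~\ref{sec:subspaces}. By Lemma~\ref{lem:mobius}, we have $1\in V$, $V^4=F$ and $\dim_kV=2^n$. Condition (C1) holds by Proposition~\ref{prop:C1}, and Proposition~\ref{prop:C2} provides a map $f\in\cale(V)$ satisfying (C2).

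For an arbitrary field $k$, take $S=F[t]$. If $k$ is infinite, we may instead choose distinct scalars $c_U\in k$, for $U\in\call$, and take
\[ S=k[u],\qquad t=\prod_{U\in\call}(u-c_U). \]
In both cases $S/tS=k^{\call}=F$. Let $R$, $\mm$, $A$ and $B$ be as in Section~\ref{sec:perturbed}. In the second case $R$ is a subring of $k[u]$, and so is a domain.

By Lemma~\ref{lem:R}, $\operatorname{Spec}R$ is a reduced curve with normalisation $\operatorname{Spec}S$. It is smooth away from $\mm$, and it has embedding dimension $2^n>1$ at $\mm$. The ideal $\mm^4=t^4S$ is an ideal of $S$, so it lies in the conductor. The local algebras $\widehat R$ and $A=R/\mm^4$ also have embedding dimension $2^n$. Hence $\widehat R$ is not regular, and $A$ is not a principal ideal algebra. The assertions about differentials are the three parts of Theorem~\ref{thm:criterion}.
\end{proof}

\begin{example}
For $k=\mathbb{Q}$ or $k=\mathbb{C}$ and $n=14$, we obtain a subalgebra $R$ of finite codimension in $k[u]$ such that $\Omega_R$ embeds in $k[u]\,du$. Its singular point has embedding dimension $16384$. It has one branch for each $\FF_2$-subspace of $\FF_{2^{14}}$ of dimension at most three, and one for each four-dimensional subspace whose subspace polynomial has no term in $X^8$. We have not tried to minimise these numbers.
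\end{example}

\begin{remark}
The tangent cone $C$ of our singularity does have torsion differentials: by Lemma~\ref{lem:cone} and Proposition~\ref{prop:C1}, the torsion of $\Omega_C$ is $\Lambda^2V$, concentrated in degree two. It is the perturbation by $f$ that removes it.

The image of $Ft^3$ in $S/R$ is isomorphic to $F/V^3$ and is annihilated by $\mm$. So the Cohen--Macaulay type of $R_\mm$ is at least $|\calt|$, and $R$ is not Gorenstein. The completion $\widehat R$ has $|\call|$ minimal primes, even when $R$ is a domain. Our examples therefore leave open the Gorenstein and the unibranch cases of the conjecture.
\end{remark}

\end{document}
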